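# From $W_1$ to $W_\infty$: contraction and Gaussian isoperimetry for diffusions with negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For diffusions whose curvature is bounded below by an arbitrary negative constant, we prove that exponential contraction in $W_1$ implies exponential contraction in $W_\infty$. Both are equivalent to a uniform Gaussian isoperimetric inequality for the transition probabilities, and even to a uniform bound on the variance of Lipschitz observables. The constants do not depend on the dimension, and neither reversibility nor time homogeneity is needed. In particular, a drift that is dissipative at large distances contracts every $W_p$, $1\le p\le\infty$, at every temperature. This solves a problem going back to Cattiaux and Guillin and posed explicitly by F.-Y. Wang. In that setting we also obtain a dimension-free, time-uniform log-Sobolev inequality with the optimal exponential factor. The results cover manifolds, kinetic Langevin equations and, uniformly in the number of particles, weakly interacting mean-field systems.

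## 1. Introduction

### 1.1 The problem and previous results

Let $P_{s,t}$ be the transition kernels of
$$dX_t=b_t(X_t)\,dt+\sqrt2\,dB_t\qquad\text{in }\mathbb R^d, \tag{1}$$
where $b$ is continuous. Suppose that for some $0<K\le L$ and $R\ge0$,
$$\langle b_t(x)-b_t(y),x-y\rangle\le\begin{cases}L|x-y|^2&\text{for all }x,y,\\-K|x-y|^2&\text{if }|x-y|>R.\end{cases}\tag{D}$$
Any other constant temperature reduces to (1) by scaling. When $R=0$, Bakry–Émery theory gives Wasserstein contraction, commutation of the gradient with the semigroup, and log-Sobolev inequalities. The problem is whether this theory survives when $R>0$, and in particular whether
$$W_p(\mu P_{s,t},\nu P_{s,t})\le Ce^{-\lambda(t-s)}W_p(\mu,\nu).\tag{2}$$
For $p=\infty$, this is equivalent to the strong commutation $|\nabla P_{s,t}f|\le Ce^{-\lambda(t-s)}P_{s,t}|\nabla f|$.

The best previous results known to us are the following.

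- Eberle [E] proved (2) for $p=1$ by reflection coupling.
- Cattiaux and Guillin [CG, §6.4] obtained $p=2$ in dimension one and for independent coordinates, with a positive rate when the negative curvature is small. They left the general case open.
- Luo and J. Wang [LW] bounded $W_p(\delta_xP_t,\delta_yP_t)$ with $|x-y|+|x-y|^{1/p}$ in place of $|x-y|$. This gives no gradient bound.
- F.-Y. Wang [W1] proved (2) for all $p$ under ultracontractivity, which already fails for the Ornstein–Uhlenbeck process. He asked whether (D), or positive Bakry–Émery curvature outside a compact subset of a manifold, implies (2) for all $p$ with constants independent of $p$.
- Monmarché [M1, M2] obtained finite $p$ by synchronous coupling, at high temperature or under a spectral condition. He records in [M2] that $p=2$ is open at low temperature even for gradient drifts, and suggests that it could fail. He also shows that synchronous coupling cannot handle all $p$ at once.
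- For reflected gradient dynamics in a domain, a $W_2$ contraction with a dimension-dependent prefactor appears in [P].

A log-Sobolev inequality for the *invariant measure* under (D) was proved non-constructively in [W1]. Explicit constants [MW] and time-uniform versions [MRW] were known at high temperature and in perturbative settings, with dependence on $d$. For kinetic equations, [HKMR] proves convergence *to equilibrium* in $W_2$ and in entropy. It also proves a log-Sobolev inequality for the invariant measure of weakly interacting particles, uniformly in their number.

### 1.2 The general theorem

Let $E$ be a complete connected Riemannian manifold without boundary. We write $|x-y|$ for its distance and $|\nabla f|(x)=\limsup_{y\to x}|f(y)-f(x)|/|x-y|$. Let $\Phi$ and $\varphi$ be the distribution function and density of a standard normal variable $\xi$, and let $I=\varphi\circ\Phi^{-1}$.

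For a probability measure $\nu$, put $\nu^+(A)=\liminf_{r\downarrow0}(\nu(A^r)-\nu(A))/r$, where $A^r$ is the $r$-neighbourhood of $A$. We say that $\nu$ satisfies

- $\mathrm{GI}(S)$ if $I(\nu(A))\le S\,\nu^+(A)$ for all Borel sets $A$;
- $\mathrm{LSI}(\Lambda)$ if $\operatorname{Ent}_\nu f^2\le2\Lambda\,\nu|\nabla f|^2$ for all bounded Lipschitz $f$.

Write $\nu\approx_\beta\nu'$ if $|\Phi^{-1}(\nu(A))-\Phi^{-1}(\nu'(A))|\le\beta$ for all Borel $A$, equal infinite values being allowed.

**Definition.** A sequence $(Q_n)_{n\ge1}$ of Markov kernels on $E$ is *$(\alpha,\sigma,\ell)$-regular* if, for all $n,x,y$:

- **(R1)** $W_\infty(\delta_xQ_n,\delta_yQ_n)\le\alpha|x-y|$;
- **(R2)** $\delta_xQ_n$ is absolutely continuous and satisfies $\mathrm{GI}(\sigma)$;
- **(R3)** $\delta_xQ_n\approx_{\ell|x-y|}\delta_yQ_n$.

These are one-step conditions, and $\alpha$ may be arbitrarily large. They hold for the time-one kernels of diffusions with curvature bounded below and of kinetic equations with Lipschitz forces (Section 4). They also hold for every chain $X_n=T_n(X_{n-1})+\xi_n$ with uniformly Lipschitz maps and standard Gaussian noise.

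Put $P_{m,n}=Q_{m+1}\cdots Q_n$ and $\mathcal K=\{\delta_xP_{m,n}:x\in E,\ m<n\}$, and let
$$w_p(k)=\sup_m\sup_{x\ne y}\frac{W_p(\delta_xP_{m,m+k},\delta_yP_{m,m+k})}{|x-y|}.$$

**Theorem A.** *For a regular sequence, the following are equivalent.*

1. *There is $V>0$ with $\operatorname{Var}_\nu F\le V$ for all $\nu\in\mathcal K$ and all $1$-Lipschitz $F$.*
2. *There are $M,\lambda>0$ with $w_1(k)\le Me^{-\lambda k}$ for all $k$.*
3. *There is $S$ such that every $\nu\in\mathcal K$ satisfies $\mathrm{GI}(S)$.*
4. *There is $\Lambda$ such that every $\nu\in\mathcal K$ satisfies $\mathrm{LSI}(\Lambda)$.*
5. *There are $M',\lambda'>0$ with $w_\infty(k)\le M'e^{-\lambda'k}$ for all $k$.*

*The constants in each statement can be chosen to depend only on $\alpha,\sigma,\ell$ and the constants in any other statement.*

*Moreover, statement 2 implies $w_p(k)\le M_pe^{-\lambda k}$, with the same rate $\lambda$, for every $p<\infty$. Here $M_p$ depends only on $p,M,\lambda,\alpha,\sigma,\ell$.*

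### 1.3 Explicit constants and applications

Under (D), set
$$H=\frac{LR^2}{8},\qquad\lambda=\frac K2e^{-H},\qquad\Pi=\Big(2+LR^2+\frac LK\Big)^{cL/K},$$
where $c$ is a sufficiently large universal constant.

**Theorem B.** *Assume (D). For all $d$, $x$ and $s<t$:*

*(a) $\delta_xP_{s,t}$ satisfies $\mathrm{GI}(\Pi e^H/\sqrt L)$ and $\mathrm{LSI}(\Pi e^H/L)$.*

*(b) With $\gamma=\Pi e^{2H}e^{-\lambda(t-s)}$, for all bounded Lipschitz $f$ and all $p\in[1,\infty]$,*
$$|\nabla P_{s,t}f|\le\gamma P_{s,t}|\nabla f|,\qquad W_p(\mu P_{s,t},\nu P_{s,t})\le\gamma W_p(\mu,\nu).$$

*(c) If $\mu$ satisfies $\mathrm{LSI}(\Lambda_0)$, then $\mu P_{s,t}$ satisfies $\mathrm{LSI}(\Pi e^H/L+\gamma^2\Lambda_0)$.*

*For fixed $K,L$ and $R\to\infty$, the exponent $H$ is optimal in both parts of (a) and in the rate $\lambda$.*

We do not claim that $\Pi$ or the prefactor in (b) is optimal.

**Corollary C.** *In each case below, (2) holds for all $p\in[1,\infty]$ with constants independent of $p$, and the transition probabilities satisfy GI and LSI uniformly in time and in the starting point.*

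*(a) **Manifolds.** The generator is $\Delta+Z$ on $E$, with $Z$ smooth and $\mathrm{Ric}-\nabla Z\ge K>0$ outside a compact set.*

*(b) **Kinetic equations.** The process solves $dX_t=V_t\,dt$, $dV_t=F_t(X_t,V_t)\,dt+\sqrt2\,dB_t$, with $F$ continuous and $L$-Lipschitz in $(x,v)$. For some symmetric matrix $G$ with $\kappa^{-1}\le G\le\kappa$, the field $\mathbf b_t(x,v)=(v,F_t(x,v))$ satisfies*
$$\langle G(z-z'),\mathbf b_t(z)-\mathbf b_t(z')\rangle\le-K|z-z'|^2\quad\text{for }|z-z'|>R.$$
*The constants depend only on $L,K,R,\kappa$.*

*(c) **Mean-field systems.** The process on the Euclidean space $(\mathbb R^d)^N$ solves*
$$dX^i_t=b(X^i_t)\,dt+\frac1N\sum_{j=1}^Nk(X^i_t,X^j_t)\,dt+\sqrt2\,dB^i_t.$$
*Here $b$ satisfies (D), and $k$ is $\eta$-Lipschitz in each variable, with $\eta$ below a positive threshold $\eta_0(L,K,R)$. The constants do not depend on $N$.*

### 1.4 Method and credit

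We do not construct a contracting coupling. For a set $A$, the function $\Phi^{-1}(Q_n1_A)$ is Lipschitz, so $W_1$ contraction makes its conditional expectation, a bounded number of steps earlier, nearly constant. This forces Gaussian isoperimetry. Isoperimetry gives backward decay of entropy, and the coarea formula turns that decay into an $L^1$ gradient bound.

We use several earlier ideas:

- the local isoperimetric inequalities of Bakry and Ledoux [BL];
- the passage from concentration to isoperimetry, due to E. Milman [Mi] and Ledoux [Le];
- Wang's use of Harnack inequalities to prove hyperboundedness [W3];
- the martingale concentration argument of [DGW];
- Conforti's controlled reflection coupling [Co].

The relation $\approx_\beta$ is known in statistics as Gaussian differential privacy [DRS].

## 2. Preliminaries

Throughout, $p$ and $q$ are conjugate exponents. Put $\theta=\varphi/\Phi$, so that $I(\Phi(z))=\theta(z)\Phi(z)$. The function $\theta$ is decreasing, and for $t\ge0$,
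$$\theta(-t)\ge\max(t,3/4),\qquad\Phi(-t)\ge\varphi(t+1)\ge4e^{-(t+3)^2/2}.\tag{3}$$
We use the standard bound $I(a)\le a\sqrt{2\log(1/a)}$. Conversely, (3) gives $a\sqrt{2\log(1/a)}\le5I(a)$ for $a\le1/2$.

We need four classical facts. In the first three, $\nu$ is absolutely continuous.

**(F1)** [BM] $\mathrm{GI}(S)$ is equivalent to $I(\nu f)\le\nu I(f)+S\nu|\nabla f|$ for all Lipschitz $f:E\to[0,1]$.

**(F2)** [BH] For bounded Lipschitz $f$, $\int\nu^+(f>t)\,dt\le\nu|\nabla f|$.

**(F3)** [BL, BH, BGL] $\mathrm{GI}(S)$ implies:

- $\mathrm{LSI}(S^2)$;
- $\nu(\operatorname{dist}(\cdot,D)>r)\le e^{-r^2/2S^2}$ whenever $\nu(D)\ge1/2$;
- $\|f-\operatorname{med}f\|_q\le4S\|\nabla f\|_q$ for $1\le q\le2$, by Cheeger's inequality.

In turn, $\mathrm{LSI}(\Lambda)$ implies $\operatorname{Var}_\nu f\le\Lambda\nu|\nabla f|^2$ and makes every $1$-Lipschitz function $\Lambda$-subgaussian. Here $Y$ is *$v$-subgaussian* if $\mathbb Ee^{t(Y-\mathbb EY)}\le e^{t^2v/2}$ for all $t$.

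**(F4)** (Kuwada duality [K], as stated in [W1, Proposition 3.1].) For a Markov kernel $P$ and $p\in[1,\infty]$, the following are equivalent:

- $|\nabla Pf|(x)\le C\|\nabla f\|_{L^q(\delta_xP)}$ for all $x$ and all bounded Lipschitz $f$;
- $W_p(\mu P,\nu P)\le CW_p(\mu,\nu)$ for Dirac masses;
- the same bound for all $\mu,\nu$.

In particular, $w_p$ is submultiplicative. If $\mu$ satisfies $\mathrm{GI}(S)$ and $Q$ satisfies (R1) and (R2), then
$$I(\mu Qf)\le\mu I(Qf)+S\mu|\nabla Qf|\le\mu QI(f)+(\sigma+\alpha S)\,\mu Q|\nabla f|.\tag{4}$$
Hence $\delta_xP_{m,m+k}$ satisfies $\mathrm{GI}(\sigma_k)$, where $\sigma_k=\sigma(1+\alpha+\dots+\alpha^{k-1})$.

We also use the following elementary *splitting*. If $|g(x)-g(y)|\le2a+\varepsilon|x-y|$ for all $x,y$, then $g$ is uniformly within $a$ of the $\varepsilon$-Lipschitz function $a+\inf_y[g(y)+\varepsilon|\cdot-y|]$.

Finally, let $T_\beta(u)=\Phi(\Phi^{-1}(u)+\beta)$. By taking complements, $\nu\approx_\beta\nu'$ is equivalent to $\nu(A)\le T_\beta(\nu'(A))$ for all $A$. Since $T_\beta$ is concave, this extends to $[0,1]$-valued functions. The relation is therefore preserved by mixtures and by applying a common kernel. In particular, every $P_{m,n}$ with $m<n$ satisfies (R3).

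**Lemma 1.** *Let $1<p<\infty$. If $\nu\approx_\beta\nu'$, then*
$$\nu|f|\le e^{(p-1)\beta^2/2}\|f\|_{L^q(\nu')},\qquad\mathrm{TV}(\nu,\nu'):=\sup_A|\nu(A)-\nu'(A)|\le1-2\Phi(-\beta/2).\tag{5}$$
*If a kernel $P$ satisfies (R3), then*
$$|\nabla Pf|(x)\le\ell\|\xi\|_p\inf_{c\in\mathbb R}\|f-c\|_{L^q(\delta_xP)},\tag{6}$$
*and, for bounded $f\ge0$,*
$$|\nabla Pf|^2(x)\le2\ell^2\,Pf(x)\operatorname{Ent}_{\delta_xP}f.\tag{7}$$

*Proof.* The two measures have the same null sets. Let $Z=d\nu/d\nu'$ and $Z_\beta=e^{\beta\xi-\beta^2/2}$. For $c>0$,
$$\nu'(Z-c)_+=\sup_A[\nu(A)-c\nu'(A)]\le\sup_z[\Phi(z+\beta)-c\Phi(z)]=\mathbb E(Z_\beta-c)_+ .$$
Both variables have mean one, so $Z$ is dominated by $Z_\beta$ in the convex order. Hölder's inequality gives the first part of (5), and $c=1$ gives the second. Also,
$$\|Z-1\|_p\le\|Z_\beta-1\|_p=\beta\|\xi\|_p+o(\beta),$$
which gives (6).

For (7), we may assume $\inf f>0$. Put $r=|x-y|$ and apply (5) with $q=1+tr$, where $t>0$ is fixed. This gives
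$$\log Pf(y)-\log Pf(x)\le r\Big(t\,\frac{\operatorname{Ent}_{\delta_xP}f}{Pf(x)}+\frac{\ell^2}{2t}\Big)+O(r^2).$$
The same holds with $x$ and $y$ exchanged, and the bracket is continuous in $x$ by (5). Let $y\to x$ and optimize in $t$. ∎

The next lemma is our source of isoperimetric bounds.

**Lemma 2.** *Let $\nu=\mu P$, where every $\delta_yP$ satisfies $\mathrm{GI}(\sigma)$. Let $a=\nu(A)\in(0,1)$ and $s=\sqrt{2\log(2/a)}$. If*
$$\mu\big(P1_A>\Phi(z)\big)\le e^{-s^2/2},$$
*then both $\nu^+(A)$ and $\nu^+(A^c)$ are at least $\dfrac{\theta(z)}{2\sigma s}I(a)$.*

*Proof.* Put $u=P1_A$. By Fatou's lemma and the symmetry of $I$, both boundary measures are at least $\mu I(u)/\sigma$. Since $\mu u=a$ and $e^{-s^2/2}=a/2$,
$$\mu I(u)\ge\theta(z)\,\mu\big(u1_{u\le\Phi(z)}\big)\ge\theta(z)\,a/2 .$$
Finally, $I(a)\le as$. ∎

With this notation, (3) shows that
$$a\ge\tfrac12\Phi(-t),\ t\ge0\quad\Longrightarrow\quad s\le t+3.\tag{8}$$

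**Lemma 3.** *Suppose that every $\delta_xP$ satisfies $\mathrm{GI}(S)$, and that $|\nabla P1_A|\le\varepsilon I(P1_A)$ for all Borel $A$. Then $|\nabla Pf|\le\varepsilon S\,P|\nabla f|$ for all bounded Lipschitz $f$.*

*Proof.* Write $Pf(y)-Pf(x)=\int[P1_{f>t}(y)-P1_{f>t}(x)]\,dt$. The integral is over a bounded interval, and the functions $P1_{f>t}$ are uniformly Lipschitz. The reverse Fatou lemma and (F2) give, with $\nu=\delta_xP$,
$$|\nabla Pf|(x)\le\varepsilon\int I(\nu(f>t))\,dt\le\varepsilon S\,\nu|\nabla f|.\qquad∎$$

## 3. Proof of Theorem A

The implications $3\Rightarrow4\Rightarrow1$ follow from (F3), and $5\Rightarrow2$ is trivial. We prove $1\Rightarrow2\Rightarrow3\Rightarrow5$.

All hypotheses are invariant under shifts of time. We therefore start at time $0$ from a point $x$. We denote the chain by $(X_j)$ and put $\mu_j=\delta_xP_{0,j}$.

### 3.1 Bounded variance implies $W_1$ contraction

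By (6) with $p=2$ and Kantorovich–Rubinstein duality, $w_1(j)\le B:=\ell\sqrt V$ for all $j\ge1$.

Fix $y\ne x$, and set $\nu_j=\delta_yP_{0,j}$ and $e_j=\mathrm{TV}(\mu_j,\nu_j)/|x-y|$. Then $e_1\le\ell$. If $e_j>0$, write
$$\mu_j-\nu_j=e_j|x-y|\,(\pi-\pi')$$
with probability measures $\pi,\pi'$. By duality, $W_1(\pi,\pi')\le B/e_j$. The total variation bound in (5) is concave and increasing in $\beta$. Integrating it against an optimal coupling of $\pi$ and $\pi'$ gives
$$e_{j+1}\le e_j\big[1-2\Phi(-\ell B/2e_j)\big].$$
As long as $e_j\ge\delta/\sqrt V$, it therefore decreases at each step by at least the fixed factor $1-2\Phi(-B^2/2\delta)$. Hence, for each $\delta\in(0,1/2]$, there is $k=k(\delta,B)$ such that
$$\mathrm{TV}(\delta_xP_{m,m+k},\delta_yP_{m,m+k})\le\delta\quad\text{for all }m\text{ and all }|x-y|\le\sqrt V.$$

Call these two measures $\nu,\nu'$, and let $F$ be $1$-Lipschitz. Their minimum $\omega=\nu\wedge\nu'$ has mass at least $1/2$, and
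$$\Big|\int(F-\nu F)\,d\omega\Big|=\Big|\int(F-\nu F)\,d(\nu-\omega)\Big|\le\sqrt{\delta V}.$$
The same holds for $\nu'$, so $|\nu F-\nu'F|\le4\sqrt{\delta V}$. Subdividing geodesics shows that $G=P_{1,k+1}F$ satisfies
$$|G(x)-G(y)|\le4\sqrt\delta\,(\sqrt V+|x-y|)\quad\text{for all }x,y.$$
By splitting, $G$ has standard deviation at most $6\sqrt{\delta V}$ under every $\delta_xQ_1$. Now (6) gives $w_1(k+1)\le6B\sqrt\delta$, which is at most $1/2$ for small $\delta$. Submultiplicativity proves statement 2.

### 3.2 $W_1$ contraction implies Gaussian isoperimetry

Put $V=\sigma^2\sum_{j\ge0}w_1(j)^2$ and $v=\ell^2V$. For $1$-Lipschitz $F$, the $j$-th increment of the martingale $P_{j,n}F(X_j)$ is conditionally $\sigma^2w_1(n-j)^2$-subgaussian, by (R2) and (F3). So $F$ is $V$-subgaussian under every measure in $\mathcal K$.

Choose $k$ such that
$$w_1(k-1)\le\frac1{64(1+v)}.$$
We claim that every $\mu_n$ satisfies $\mathrm{GI}(S)$ with
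$$S=80\sqrt{1+v}\;\sigma_k.\tag{9}$$
For $n\le k$ this follows from (4). For $n>k$ we apply Lemma 2 with $\mu=\mu_{n-k}$ and $P=P_{n-k,n}$. It suffices to treat $0<a=\mu_n(A)\le1/2$. Define
$$g=\Phi^{-1}(Q_n1_A),\qquad u=P_{n-k,n-1}\Phi(g)=P1_A,\qquad h=P_{n-k,n-1}g.$$
By (R3), $g$ is finite and $\ell$-Lipschitz. Thus $u$ and $h$ are $\ell w_1(k-1)$-Lipschitz. Under $\mu$ they are $\varepsilon^2$-subgaussian, where
$$\varepsilon=\frac1{4s_0},\qquad s_0=16\sqrt{1+v}.$$
Let $s=\sqrt{2\log(2/a)}$.

*Case $s\le s_0$.* Outside a set of $\mu$-measure at most $e^{-s^2/2}$, we have $u\le a+\varepsilon s\le3/4$. Since $\theta(\Phi^{-1}(3/4))>2/5$, Lemma 2 gives the constant $5s_0\sigma_k=S$.

*Case $s>s_0$.* The variable $g(X_{n-1})$ has mean $\mu h$ and variance at most $v$. It is therefore at least $\mu h-\sqrt v$ with probability at least $1/2$, and so $a\ge\frac12\Phi(\mu h-\sqrt v)$. Since $s>3$, (8) gives
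$$\mu h\le\sqrt v+3-s\le-3s/4.$$
Outside a set of $\mu$-measure at most $e^{-s^2/2}$, it follows that $h\le\mu h+\varepsilon s\le-s/2$.

Let $y$ be such a point, and put $z=s/(2\sqrt{1+v})\ge8$. With $\xi$ independent of the chain, the subgaussian tail bound and (3) give
$$u(y)=\mathbb P\big(g(X_{n-1})+\xi\ge0\mid X_{n-k}=y\big)\le e^{-h(y)^2/2(1+v)}\le e^{-z^2/2}\le\Phi(-z/2).$$
Since $\theta(-z/2)\ge z/2$, Lemma 2 gives the constant $8\sqrt{1+v}\,\sigma_k\le S$. This proves (9).

### 3.3 Gaussian isoperimetry implies $W_\infty$ contraction

Let $f$ be bounded with $\inf f>0$. Put $f_j=P_{j,n}f$ and $\mathcal E_j=\operatorname{Ent}_{\mu_j}f_j$. For $1\le j<n$, the log-Sobolev inequality for $\mu_j$, followed by (7), gives
$$\mathcal E_j\le\frac{S^2}2\int\frac{|\nabla f_j|^2}{f_j}\,d\mu_j\le S^2\ell^2\int\operatorname{Ent}_{\delta_yQ_{j+1}}f_{j+1}\;\mu_j(dy)=S^2\ell^2(\mathcal E_{j+1}-\mathcal E_j).$$
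So $\mathcal E_j\le\vartheta^2\mathcal E_{j+1}$, where $\vartheta^2=S^2\ell^2/(1+S^2\ell^2)<1$. One more application of (7) yields
$$|\nabla P_{0,n}f|^2(x)\le2\ell^2\vartheta^{2(n-1)}\,\mu_nf\,\operatorname{Ent}_{\mu_n}f.$$
This extends to indicators, by adding a constant and letting it tend to zero. Apply it to whichever of $A$ and $A^c$ has $\mu_n$-measure at most $1/2$. We obtain
$$|\nabla P_{0,n}1_A|\le\ell_nI(P_{0,n}1_A),\qquad\ell_n:=5\ell\vartheta^{n-1}.\tag{10}$$
Lemma 3 and (F4) give
$$w_\infty(n)\le5S\ell\,\vartheta^{n-1},$$
which is statement 5.

### 3.4 The rate does not depend on $p<\infty$

It suffices to treat $p\ge2$. Define
$$c_n=\sup\big\{|\nabla P_{0,n}f|(x):f\text{ bounded},\ \|f\|_{L^q(\mu_n)}\le1\big\}.$$
By (6), $c_n\le\ell\|\xi\|_p$. By (F3) and (F4), it is enough to bound $e^{\lambda n}c_n$ uniformly in $n$ and $x$.

Take such an $f$, and let $k<n$. Put
$$h=P_{n-k,n}f,\qquad D=\{P_{n-k,n}|f|^q\le2\},\qquad r=\operatorname{dist}(\cdot,D).$$
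Then $\mu_{n-k}(D)\ge1/2$, so (F3) gives $\mu_{n-k}(e^{r^2/4S^2})\le2$. By (10), the kernel $P_{n-k,n}$ satisfies (R3) with constant $\ell_k$. Hence (5) gives
$$|h|\le2e^{p\ell_k^2r^2/2}.$$

Write $h=h'+h''$, where $h'$ is $h$ truncated to $[-6,6]$. Then $h''$ vanishes unless $p\ell_k^2r^2>1$. If $k$ is so large that $p\ell_k^2\le1/(8S^2)$, it follows that
$$\|h''\|_{L^q(\mu_{n-k})}\le\|h''\|_{L^2(\mu_{n-k})}\le3\exp\Big(-\frac1{16pS^2\ell_k^2}\Big).$$
The right side is doubly exponentially small in $k$. Fix $k$ so that it is at most $\frac12e^{-\lambda k}$.

By (6), $Q_{n-k}h'$ is $6\ell$-Lipschitz. Therefore, for $n>k$,
$$c_n\le6\ell Me^{-\lambda(n-k-1)}+\tfrac12e^{-\lambda k}c_{n-k}.$$
By induction, $e^{\lambda n}c_n$ is bounded. This completes the proof of Theorem A. ∎

## 4. Diffusions are regular

### 4.1 Two criteria

For the equations with additive noise considered here, the solution at a given time is a continuous function $\Xi(\omega)$ of the Brownian path. Write $\|h\|^2=\int|\dot h|^2$ for the Cameron–Martin norm. Suppose that
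$$|\Xi(\omega+h)-\Xi(\omega)|\le a+\sigma\|h\|\quad\text{for all }\omega,h.$$
Borell's isoperimetric inequality on Wiener space [Bo] then shows that the law $\nu$ of $\Xi$ satisfies
$$\nu\big(\operatorname{dist}(\cdot,D)\le a+\sigma r\big)\ge T_r(\nu(D)).\tag{11}$$
For $a=0$, this gives $\mathrm{GI}(\sigma)$. Absolute continuity follows, in both the elliptic and the kinetic case, from Girsanov's theorem.

For (R3), let $X$ start from $x$ and be driven by $B$. Let $Y$ start from $y$ and be driven by $B+\int u$, with $u$ adapted. We claim that
$$\int_0^\tau|u|^2\le\beta^2\ \text{ and }\ X_\tau=Y_\tau\ \text{ a.s.}\quad\Longrightarrow\quad\delta_xP_{0,\tau}\approx_\beta\delta_yP_{0,\tau}.\tag{12}$$
Indeed, extend $u$ beyond time $\tau$ so that its total energy is exactly $\beta^2$. Then $U=-\int u\,dB$ has law $\mathcal N(0,\beta^2)$, and Girsanov's theorem gives
$$P_{0,\tau}1_A(y)=\mathbb E\big[e^{U-\beta^2/2}1_A(X_\tau)\big].$$
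Among events of a given probability $a$, this expectation is largest on an upper level set of $U$, where it equals $T_\beta(a)$.

### 4.2 Elliptic equations

Assume only the first line of (D). Then $P_{s,s+\tau}$ satisfies (R1)–(R3) with
$$\alpha=e^{L\tau},\qquad\sigma(\tau)^2=\frac{e^{2L\tau}-1}{L},\qquad\ell(\tau)^2=\frac L{1-e^{-2L\tau}}.\tag{13}$$

Here and in Section 5 we may assume that $b$ is locally Lipschitz in $x$. Mollification in $x$ preserves each line of (D), the solutions converge pathwise, and the conclusions pass to the limit.

The first two constants in (13) come from Gronwall's lemma and (11). For the third, take $s=0$ and, as in [ATW], set
$$u_t=\sqrt2\,\ell(\tau)^2|x-y|\,e^{-Lt}\,\frac{X_t-Y_t}{|X_t-Y_t|}$$
until the processes meet, and $u_t=0$ afterwards. Before they meet,
$$\frac d{dt}\big(e^{-Lt}|X_t-Y_t|\big)\le-2\ell(\tau)^2|x-y|e^{-2Lt}.$$
They therefore meet by time $\tau$. Since $\int_0^\tau|u|^2\le\ell(\tau)^2|x-y|^2$, (12) applies.

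### 4.3 Kinetic equations

For $L$-Lipschitz $F$, conditions (R1) and (R2) again follow from Gronwall's lemma and (11).

Given starting points $(x,v)$ and $(x',v')$, let $\zeta$ be the cubic polynomial with
$$\zeta_0=x'-x,\qquad\dot\zeta_0=v'-v,\qquad\zeta_1=\dot\zeta_1=0.$$
Then $(X+\zeta,V+\dot\zeta)$ solves the equation driven by $B+\int u$, where
$$\sqrt2\,u=\ddot\zeta+F_t(X,V)-F_t(X+\zeta,V+\dot\zeta).$$
This is the type of control used in [GW]. By (12), condition (R3) holds at time one with $\ell\le C(1+L)$, for a universal $C$.

### 4.4 Manifolds

If $\mathrm{Ric}-\nabla Z\ge-L$ with $L>0$, the diffusion does not explode and $|\nabla P_tf|\le e^{Lt}P_t|\nabla f|$ [W2, §2.3]. This gives (R1). We recall the argument of [BL], which does not use reversibility.

Let $f:E\to(0,1)$ be smooth and constant outside a compact set. Put $f_s=P_{t-s}f$ and $J(s)=P_sI(f_s)$. Since $I''=-1/I$, Itô's formula and the Cauchy–Schwarz inequality give
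$$-J'=P_s\frac{|\nabla f_s|^2}{I(f_s)},\qquad-JJ'\ge(P_s|\nabla f_s|)^2\ge e^{-2Ls}|\nabla P_tf|^2 .$$
Integrating the second relation gives $|\nabla P_tf|\le\ell(t)I(P_tf)$. Inserting this in the first gives
$$I(P_tf)-P_tI(f)\le\Big(\int_0^t\ell(s)e^{Ls}ds\Big)P_t|\nabla f|.$$
The integral is finite. By approximation, these two bounds are (R3) and (R2).

In all three settings, the constants in (R1) and (R2) stay bounded for short times. By (4) and submultiplicativity, conclusions at multiples of a fixed time step therefore extend to all times.

## 5. Proof of Theorem B

In this section $C$ denotes universal constants.

### 5.1 A one-step estimate

**Proposition 4.** *Let $\rho\ge1$, $\varepsilon=1/(100\rho^2)$ and $r_0>0$. Let a probability measure $\mu$ and a kernel $Q$ satisfy:*

- *(i) every $\delta_xQ$ is absolutely continuous and satisfies $\mathrm{GI}(\sigma)$;*
- *(ii) $\mu(\operatorname{dist}(\cdot,D)>r_0(1+r))\le e^{-r^2/2}$ for all $r\ge0$, whenever $\mu(D)\ge1/4$;*
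- *(iii) $\delta_xQ\approx_\beta\delta_yQ$ with $\beta=2\rho+\varepsilon|x-y|/r_0$.*

*Then $\nu=\mu Q$ satisfies $\mathrm{GI}(C\sigma\rho\, e^{\rho^2/2})$ and $\mathrm{LSI}(C\sigma^2\rho^3e^{\rho^2/2})$.*

The log-Sobolev constant is much smaller than the square of the isoperimetric constant, so it needs a separate argument.

*Proof.* **Isoperimetry.** Let $a=\nu(A)\in(0,1)$, $s=\sqrt{2\log(2/a)}$ and $g=\Phi^{-1}(Q1_A)$. By splitting, $g$ is within $\rho$ of an $(\varepsilon/r_0)$-Lipschitz function $g_1$. Replacing $A$ by $A^c$ if necessary, we may assume that $g_1$ has a $\mu$-median $-h\le0$.

Then $a\ge\frac12\Phi(-h-\rho)$, so $s\le h+4\rho$ by (8). By (ii), outside a set of measure at most $e^{-s^2/2}$,
$$g\le-h+\rho+\varepsilon(1+s)\le z:=\rho+\rho^{-1}-h/2.$$
If $h\le8\rho$, then
$$\frac{\theta(z)}s\ge\frac{\varphi(\rho+\rho^{-1})}{12\rho}\ge\frac{e^{-\rho^2/2}}{C\rho}.$$
If $h>8\rho$, then $z\le-h/4$ and $\theta(z)/s\ge1/6$. Lemma 2 gives the claim.

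**Hyperboundedness.** Suppose $\nu f^2\le1$. Put $D=\{Qf^2\le2\}$ and $Y=(\operatorname{dist}(\cdot,D)/r_0-1)_+$. By (ii), $\mu e^{Y^2/4}\le2$. By (5) and (iii),
$$(Qf)^4\le4\exp\big(2(2\rho+\varepsilon+\varepsilon Y)^2\big)\le4e^{18\rho^2+Y^2/4}.$$
Therefore
$$\|Q\|_{L^2(\nu)\to L^4(\mu)}\le e^{6\rho^2}.\tag{14}$$

Interpolate with $\|Q\|_{L^1(\nu)\to L^1(\mu)}=1$. For bounded $h>0$ with $\nu h=1$, and $t\in[0,1]$,
$$\|Qh\|_{L^{1/(1-3t/4)}(\mu)}\le e^{6\rho^2t}\|h\|_{L^{1/(1-t/2)}(\nu)}.$$
Differentiating at $t=0$ gives $\operatorname{Ent}_\mu Qh\le\frac23\operatorname{Ent}_\nu h+8\rho^2$. On the other hand, (i) gives $\operatorname{Ent}_\nu f^2\le\operatorname{Ent}_\mu Qf^2+2\sigma^2\nu|\nabla f|^2$. Combining the two,
$$\operatorname{Ent}_\nu f^2\le6\sigma^2\nu|\nabla f|^2+24\rho^2\,\nu f^2.\tag{15}$$

**Poincaré inequality.** Let $f$ be bounded and Lipschitz. Subtract a constant so that $0$ is a $\mu$-median of $Qf$. Put $w(x)=\operatorname{Var}_{\delta_xQ}f$, so that $\mu w\le\sigma^2\nu|\nabla f|^2$. The sets
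$$D_\pm=\{\pm Qf\le0,\ w\le4\mu w\}$$
have measure at least $1/4$. Let $G$ be the set of points within distance $11\rho r_0$ of both. By (ii), $\mu(G^c)\le2e^{-50\rho^2}$.

For $x\in G$, choose $y\in D_+\cup D_-$ with $|x-y|\le12\rho r_0$ and $Qf(x)Qf(y)\le0$. By (5) and (iii), the measure $\delta_xQ\wedge\delta_yQ$ has mass at least $2\Phi(-\rho-\rho^{-1})$. Integrate the inequality
$$(Qf(x)-Qf(y))^2\le2(f-Qf(x))^2+2(f-Qf(y))^2$$
against this measure. We obtain
$$Qf(x)^2\le\frac{w(x)+4\mu w}{\Phi(-\rho-\rho^{-1})}\le C\rho\, e^{\rho^2/2}\,(w(x)+4\mu w).$$
On the complement of $G$, (14) gives
$$\int_{G^c}(Qf)^2d\mu\le\sqrt2\,e^{12\rho^2-25\rho^2}\nu f^2\le\tfrac12\nu f^2 .$$
Since $\nu f^2=\mu w+\mu(Qf)^2$, we conclude that
$$\operatorname{Var}_\nu f\le C\sigma^2\rho\, e^{\rho^2/2}\,\nu|\nabla f|^2.$$

Rothaus' lemma [BGL] states that $\operatorname{Ent}_\nu f^2\le\operatorname{Ent}_\nu(f-\nu f)^2+2\operatorname{Var}_\nu f$. Together with (15), it proves the log-Sobolev inequality. ∎

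### 5.2 Proof of (a)

Set $\rho^2=1+LR^2/4$ and $r_0=R+K^{-1/2}$. Define $\tau=\tau_1+\tau_2$ by
$$e^{K\tau_1}=100\rho^2\sqrt{2L}\,r_0,\qquad e^{2L\tau_2}=2+LR^2 .$$
Since $\sqrt L\,r_0\le3\rho\sqrt{L/K}$, (13) gives
$$L\sigma(\tau)^2\le4\rho^2\big(425\rho^3\sqrt{L/K}\big)^{2L/K}.\tag{16}$$
This proves (a) when $t-s\le\tau$. Otherwise, apply Proposition 4 to $\mu=\delta_xP_{s,t-\tau}$ and $Q=P_{t-\tau,t}$. Condition (i) holds with $\sigma=\sigma(\tau)$.

For (ii), compare the solutions driven by $\omega$ and by $\omega+h$. Their distance $r$ satisfies $\dot r\le-Kr+\sqrt2|\dot h|$ whenever $r>R$. Hence $r\le R+\|h\|/\sqrt K$ at all times. Now (11) and $\Phi^{-1}(1/4)>-1$ give (ii).

For (iii), couple synchronously for time $\tau_1$. The distance is then at most $\max(R,e^{-K\tau_1}|x-y|)$, almost surely. Apply (13) over the remaining time $\tau_2$, and recall that $\approx_\beta$ is preserved by mixtures. We obtain $\delta_xQ\approx_\beta\delta_yQ$ with
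$$\beta=\ell(\tau_2)\big(R+e^{-K\tau_1}|x-y|\big).$$
Since $\ell(\tau_2)^2\le2L$ and $\ell(\tau_2)^2R^2\le1+LR^2\le4\rho^2$, this gives (iii).

Finally, $\rho^2/2=H+1/2$. Proposition 4 and (16) prove (a).

### 5.3 Proof of (b) and (c)

Part (a) and Theorem A already give contraction at some positive rate. To get the stated rate, we first show that, for bounded Lipschitz $F$,
$$\operatorname{Lip}(\log P_{s,t}e^F)\le2e^He^{-\lambda(t-s)}\operatorname{Lip}(F).\tag{17}$$
The argument is that of [Co].

Take $s=0$. The Boué–Dupuis formula [BD] states that
$$\log P_{0,t}e^F(x)=\sup_u\mathbb E\Big[F(X_t)-\frac12\int_0^t|u|^2\Big].$$
Here $X$ starts from $x$ and is driven by $B+\int u$, and $u$ ranges over bounded progressive controls.

Given $u$, let $Y$ start from $y$ and be driven by $\tilde B+\int u$. Until the processes meet, $d\tilde B$ is the reflection of $dB$ in the hyperplane orthogonal to $X-Y$. Afterwards $d\tilde B=dB$. Then $\tilde B$ is a Brownian motion, and Girsanov's theorem with Jensen's inequality gives
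$$\log P_{0,t}e^F(y)\ge\mathbb E\Big[F(Y_t)-\frac12\int_0^t|u|^2\Big].$$
So it suffices to bound $\mathbb Er_t$, where $r=|X-Y|$.

The control cancels in $X-Y$. Until it hits zero, $r$ has quadratic variation $8\,dt$. Its drift is at most $Lr$, and at most $-Kr$ when $r>R$. Define $\psi$ by $\psi(0)=0$ and
$$\psi'(r)=(1+\lambda/L)\,e^{-L(r\wedge R)^2/8}-\lambda/L.$$
Then $\frac12e^{-H}\le\psi'\le1$, and
$$4\psi''+Lr\psi'=-\lambda r\quad(r<R),\qquad4\psi''-Kr\psi'\le-\lambda r\quad(r>R).$$
By the Itô–Tanaka formula, $e^{\lambda t}\psi(r_t)$ is a supermartingale. Hence $\mathbb Er_t\le2e^He^{-\lambda t}|x-y|$, which proves (17).

If $t-s\le1/L$, (b) follows from (13). Otherwise, put $t'=t-1/L$ and $\ell=\ell(1/L)\le2\sqrt L$. Fix $x$ and a set $A$ with $a=P_{s,t}1_A(x)\in(0,1/2]$. Let $g=P_{t',t}1_A$ and $F=\log(g+a)$. By (R3),
$$|\nabla F|\le\ell\,\frac{I(g)}{g+a}\le\ell\,\frac{I(a)}a .$$
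The last step holds because $I$ increases on $[0,1/2]$ and $I(g)/g$ decreases in $g$.

Since $P_{s,t'}e^F=P_{s,t}1_A+a$, which equals $2a$ at $x$, (17) yields
$$|\nabla P_{s,t}1_A|(x)\le C\sqrt L\,e^He^{-\lambda(t-s)}I(a).$$
Complementation handles $a>1/2$, and $P_{s,t}1_A$ is constant if $a\in\{0,1\}$. Lemma 3, part (a) and (F4) now give (b), after enlarging $c$.

By (b) and the Cauchy–Schwarz inequality,
$$\big|\nabla\sqrt{P_{s,t}f^2}\big|^2\le\gamma^2P_{s,t}|\nabla f|^2.$$
Part (c) follows from (a) and the decomposition
$$\operatorname{Ent}_{\mu P_{s,t}}f^2=\int\operatorname{Ent}_{\delta_xP_{s,t}}f^2\,\mu(dx)+\operatorname{Ent}_\mu P_{s,t}f^2 .$$

### 5.4 Optimality of the exponent

Let $d=1$ and $R\ge6$. Let $b=-U'$, with $U(0)=0$, be odd, continuous and piecewise linear, with slope $L$ on $|x|\le R/2-1$ and slope $-LR$ elsewhere. If $x-y=r>R$, then
$$b(x)-b(y)\le L(R-2)-LR(r-R+2)\le-Lr,$$
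so (D) holds.

The transition probabilities converge to $\pi\propto e^{-U}$. For $f(x)=\max(-1,\min(x,1))$,
$$\frac{\operatorname{Var}_\pi f}{\pi|f'|^2}\ge e^{L(R/2-2)^2/2-L/2}=e^{(1-o(1))H}.$$
Also, $\pi^+((-\infty,0])=1/\int e^{-U}\le e^{-(1-o(1))H}$. Any time-uniform LSI or GI constant is inherited by $\pi$, and is therefore at least $e^{(1-o(1))H}$.

For a reversible diffusion, a $W_1$ contraction rate cannot exceed the spectral gap [CG, §6.1]. So every contraction rate is at most $e^{-(1-o(1))H}$. ∎

## 6. Proof of Corollary C

By Section 4, it suffices in each case to verify one of the statements of Theorem A.

**(a)** The curvature is bounded below by some $-L$. Let $I_Z(x,y)$ be the index of [W1, §1], which bounds the drift of the distance under reflection coupling. Theorem 2.1(1) of [W1] gives exponential $W_1$ contraction if, for some $K_1,K_2,r_1>0$,
$$I_Z(x,y)\le\big[(K_1+K_2)1_{|x-y|\le r_1}-K_2\big]\,|x-y|.\tag{18}$$
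By the index lemma, $I_Z(x,y)$ is at most minus the integral of $\mathrm{Ric}-\nabla Z$ along the minimal geodesic from $x$ to $y$. If the exceptional compact set has diameter $D$, that geodesic spends length at most $D$ in it. Thus
$$I_Z(x,y)\le-K|x-y|+(K+L)\min(|x-y|,D).$$
This implies (18), and hence statement 2. Since (18) itself implies a lower curvature bound, the conclusion also holds under (18) alone.

**(b)** Compare the solutions driven by $\omega$ and by $\omega+h$. Let $r$ be their distance in the norm $\langle Gz,z\rangle^{1/2}$. Then
$$\dot r\le-(K/\kappa)r+\sqrt{2\kappa}\,|\dot h|\quad\text{whenever }r>\sqrt\kappa R.$$
So (11) holds at all times, with $a$ and $\sigma$ depending only on $K,R,\kappa$. Applied to the median level sets of a Lipschitz function, it gives statement 1.

**(c)** Assume $\eta\le K/2$. The full drift is one-sided Lipschitz with constant $L+2\eta$, so the regularity constants do not depend on $N$. We verify statement 1 by comparison with independent particles. Below, $C$ denotes constants depending only on $L,K,R$.

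Fix a starting point $(x_1,\dots,x_N)$. Let $\bar X^i$ be independent processes started from $x_i$, with drift
$$\bar b_t=b+\int k(\cdot,y)\,\bar\mu_t(dy),\qquad\bar\mu_t=\frac1N\sum_j\operatorname{Law}(\bar X^j_t).$$
Thus $\bar\mu_t$ is the McKean–Vlasov flow started from the empirical measure of the $x_i$. The drift $\bar b_t$ satisfies (D) with constants $2L,K/2,R$. Theorem B and tensorization give two facts:

- $\operatorname{Law}(\bar X_t)$ satisfies a Poincaré inequality with constant $C$;
- for some $T=T(L,K,R)$, the product dynamics contracts $W_2$ by a factor $1/4$ over every interval of length $T$.

Let $e_t:(\mathbb R^d)^N\to(\mathbb R^d)^N$ be the difference between the full drift and the product drift. It is $3\eta$-Lipschitz. The $i$-th component of $e_t(\bar X_t)$ is the average over $j$ of
$$k(\bar X_t^i,\bar X_t^j)-\int k(\bar X_t^i,y)\operatorname{Law}(\bar X_t^j)(dy).$$
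Each term has second moment at most $C\eta^2d$. Given $\bar X^i_t$, the terms with $j\ne i$ are independent and centred. Hence $\|e_t(\bar X_t)\|_{L^2}\le C\eta\sqrt d$.

Put $D_m=W_2(\operatorname{Law}X_{mT},\operatorname{Law}\bar X_{mT})$. On $[mT,(m+1)T]$, let $Y$ follow the product dynamics from $X_{mT}$, with the same noise as $X$. Then $W_2(\operatorname{Law}Y_t,\operatorname{Law}\bar X_t)\le CD_m$, so
$$\|e_t(Y_t)\|_{L^2}\le C\eta(D_m+\sqrt d).$$
By Gronwall's lemma, $\|X_t-Y_t\|_{L^2}$ obeys a bound of the same form. The triangle inequality gives
$$D_{m+1}\le\tfrac14D_m+C\eta(D_m+\sqrt d),\qquad D_0=0.$$
If $C\eta\le1/4$, then $D_m\le\sqrt d$ for all $m$.

Every $1$-Lipschitz function of $X_{mT}$ therefore has standard deviation at most $\sqrt C+\sqrt d$. This is statement 1 for the time-$T$ kernel, uniformly in $N$. ∎
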